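\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}

\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lozenge$}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wcol}{wcol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\setlist[enumerate]{label=\textup{(\roman*)},noitemsep}

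\begin{document}
\title[Padded decompositions and subexponential expansion]{Padded decompositions and property A for graphs of subexponential expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nabla_D(G)$ be the largest edge density of a depth-$D$ minor of a graph $G$. We prove that for every positive integer $D$, the vertex set of $G$ has a random partition such that
\begin{itemize}
\item every part has weak diameter at most $D$; and
\item every ball of radius $r$ is split with probability $\Oh\bigl(\frac{r}{D}\log(2+\nabla_D(G))\bigr)$.
\end{itemize}
This bound is optimal. It follows that every class of polynomial, or just subexponential, expansion has Yu's property A, with no assumption on the degrees. This settles the fractional form of a question of Bonamy et al., and extends the optimal padding bound of Conroy and Filtser from excluded minors to sparse shallow minors.
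\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Sparsity and decompositions.}
For a graph $G$, let $\nabla_r(G)$ be the maximum of $|E(H)|/|V(H)|$ over the minors $H$ of $G$ whose branch sets have radius at most $r$. For a class $\Cc$, let $\nabla_r(\Cc)$ be the supremum of $\nabla_r(G)$ over $G\in\Cc$. The growth of this function is the basic measure of sparsity in the theory of Ne\v{s}et\v{r}il and Ossona de Mendez~\cite{sparsity}. It is bounded exactly when $\Cc$ excludes a minor, and it is exponential for cubic expanders. In between lie the classes of \emph{polynomial expansion}, where $\nabla_r(\Cc)$ is bounded by a polynomial in $r$. Among subgraph-closed classes, these are precisely the ones with strongly sublinear separators~\cite{DN16}.

One of the main tools for graphs with an excluded minor is that they can be cut cheaply into pieces of small diameter. Call a vertex set \emph{$D$-bounded} if any two of its vertices are at distance at most $D$ in the whole graph. A partition is \emph{$D$-bounded} if all its parts are, and it \emph{splits} a set that is not contained in a single part. Klein, Plotkin and Rao~\cite{KPR93} initiated the study of \emph{padded decompositions} of $K_t$-minor-free graphs. These are random $D$-bounded partitions that split each ball of radius $r$ with probability at most $\beta r/D$. Their method gives $\beta=\Oh(t^3)$. This was improved to $\Oh(t^2)$ in~\cite{FT03}, to $\Oh(t)$ in~\cite{AGGNT19}, and to the optimal $\Oh(\log t)$ by Conroy and Filtser~\cite{CF25}.

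These arguments construct minors of unbounded depth, so they do not apply to classes of polynomial expansion. For such classes, even the following qualitative problem has, to our knowledge, remained open.

\begin{problem}\label{prob:main}
Let $\Cc$ be a class of polynomial expansion and let $\eps>0$. Is there an integer $D$ such that every graph in $\Cc$ has a random $D$-bounded partition that splits each edge with probability at most $\eps$?
\end{problem}

In the language of coarse geometry, Problem~\ref{prob:main} asks whether $\Cc$ has \emph{property A} of Yu~\cite{Yu00}. We have not seen it posed separately, but it is a common weakening of two well-known questions.

First, Bonamy et al.~\cite[Question~3]{BBEGLPS24} asked whether every class of polynomial expansion has bounded asymptotic dimension; see also~\cite{DGHM25}. This means that for some $k$ and all $r$, the $r$th power $G^r$ of each graph $G$ in the class has a $k$-coloring whose monochromatic components are $D(r)$-bounded. Bounded asymptotic dimension implies property A~\cite{HR00}. The \emph{fractional form} of their question asks only for a random color class that contains each vertex with probability at least $1/k$.

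Second, Dvo\v{r}\'ak~\cite{Dvorak16} conjectured that graphs from classes with strongly sublinear separators can be reduced to bounded treewidth by deleting a random set that contains each vertex with probability at most $\eps$. Together with~\cite{KPR93}, this too would answer Problem~\ref{prob:main}. He proved the conjecture for classes of bounded maximum degree.

\subsection*{Our results.}
We show that for decompositions into $D$-bounded parts, only minors of depth $D$ matter. Logarithms are binary unless written as $\ln$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that for every graph $G$ and positive integer $D$, there is a random $D$-bounded partition of $V(G)$ with the following property. For every vertex $v$ and positive integer $r$, the ball of radius $r$ around $v$ is split with probability at most
\[
c\cdot\frac{r}{D}\cdot\log\bigl(2+\nabla_D(G)\bigr).
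\]
\end{theorem}

For polynomial expansion the bound is $\Oh(r\log D/D)$, so the answer to Problem~\ref{prob:main} is positive. For $K_t$-minor-free graphs, $\nabla_D(G)$ is at most polynomial in $t$, and we recover the bound $\beta=\Oh(\log t)$ of~\cite{CF25} by a different proof.

Most of the work goes into the following statement about vertex weights. We write $N^s[F]$ for the set of vertices at distance at most $s$ from $F$.

\begin{lemma}\label{lem:thin}
There is a positive integer $c_0$ such that for every graph $G$, integer $s\ge0$, and nonzero function $\mu\colon V(G)\to\mathbb{R}_{\ge0}$, there is a $(c_0s)$-bounded set $F$ with $\mu(F)>0$ and
\[
\mu(N^s[F])\le c_0\bigl(1+\nabla_{c_0s}(G)\bigr)^2\cdot\mu(F).
\]
\end{lemma}

Our starting point is the method by which Bria\'nski, Micek, Pilipczuk and Seweryn~\cite{BMPS20} find large anticomplete pairs in powers of sparse graphs. They charge every ball to a hub and control the hubs by double counting. They then grow a set until its growth stalls, and collect such sets greedily. Their hub for a ball is its least vertex in an ordering that witnesses the weak coloring number $\wcol$. Used as it stands, this choice gives Lemma~\ref{lem:thin} with the factor $\wcol_{2s}(G)$, as do the neighborhood covers of~\cite{GKS17}. That is not enough, because $\wcol_s$ can be exponential in $s$ on a class of polynomial expansion~\cite{DPUY22}.

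We keep the scheme and change its ingredients. Our hubs are unions of few short paths, and the double counting is driven by the weights. This yields only a small probability that two nearby vertices agree on a hub. We amplify it by running the growth argument on the distribution of a random walk. An induction on $s$ lets us treat a path of length $\Oh(s)$ as a bounded number of points. The loss this causes is absorbed by a second growth argument, this time on balls.

Theorem~\ref{thm:main} remains useful well beyond polynomial expansion. Say that $\Cc$ has \emph{subexponential expansion} if $\liminf_{r\to\infty}\frac1r\log(2+\nabla_r(\Cc))=0$.

\begin{theorem}\label{thm:A}
Let $\Cc$ be a class of subexponential expansion, $r$ be a positive integer, and $0<\eps\le1/2$. Then there is an integer $D$ such that every $G\in\Cc$ has
\begin{enumerate}
\item a random set $Z\subseteq V(G)$ that contains each vertex with probability at least $1-\eps$, such that every component of $G^r[Z]$ is $D$-bounded in $G$; and
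\item probability distributions $\xi_v$ on $N^D[v]$, for $v\in V(G)$, such that $\|\xi_u-\xi_v\|_1\le\eps$ whenever $\dist(u,v)\le r$.
\end{enumerate}
If $\Cc$ has polynomial expansion, then one can take $D=\Oh_{\Cc}\bigl(\frac r\eps\log\frac r\eps\bigr)$.
\end{theorem}

Item (i) settles the fractional form of the question of Bonamy et al., and item (ii) is the usual formulation of property A. We make no claim here about asymptotic dimension itself, or about Dvo\v{r}\'ak's conjecture. The standard example of subdivided expanders shows that both theorems are sharp.

\begin{proposition}\label{prop:lower}
\leavevmode
\begin{enumerate}
\item For every $\gamma>0$ there is a class $\Cc$ with $\nabla_r(\Cc)\le3\cdot2^{\gamma r}$ for all $r$, for which both conclusions of Theorem~\ref{thm:A} fail for suitable $r$ and $\eps$.
\item There is a class $\Cc$ with $\nabla_r(\Cc)\le r+7$ for all $r$ such that the following holds for infinitely many $D$. For some $G\in\Cc$, every random $D$-bounded partition of $V(G)$ splits some edge with probability $\Omega(\log D/D)$.
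\end{enumerate}
\end{proposition}

\subsection*{Other related work.}
Krauthgamer and Lee~\cite{KL07} gave padded decompositions with logarithmic loss for graphs of polynomial growth, and Tu~\cite{Tu01} proved property A for subexponential growth. Since $\nabla_D(G)$ is at most the largest size of a ball of radius $D+1$, our results extend these from growth to expansion. For bounded degree, property A is well understood through the work of Elek~\cite{Elek21}. For unbounded degree, the conclusion of Problem~\ref{prob:main} was known for classes of bounded asymptotic dimension, which include classes of bounded layered treewidth~\cite{BBEGLPS24} and various geometric intersection graphs~\cite{DN22,DGHM25}. The recent preprint~\cite{scol26} concerns strong coloring numbers and shallow minors. Its text was not available to us, and we use nothing from it.

Several tools in our proof are borrowed. The rule that creates hubs in Lemma~\ref{lem:hubs} is the closure procedure of Drange et al.~\cite{Drange16}. Truncated random walks were used for local clustering by Spielman and Teng~\cite{ST13}. Ball growing goes back at least to Awerbuch and Peleg~\cite{AP90}. The random radii in Section~\ref{sec:main} follow Linial and Saks~\cite{LS93}, and a related passage from covers to padded decompositions appears in~\cite{CF25}.

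\subsection*{Organization.}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:thin} contains the proof of Lemma~\ref{lem:thin}, from which Theorem~\ref{thm:main} is derived in Section~\ref{sec:main}. Section~\ref{sec:A} gives Theorem~\ref{thm:A} and an application to embeddings into Hilbert space. Proposition~\ref{prop:lower} is proved in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

We consider only finite simple graphs with at least one vertex. Distances are always measured in the graph $G$ under discussion, and $N^r[v]$ stands for $N^r[\{v\}]$. Two distinct vertices are adjacent in $G^r$ if their distance in $G$ is at most $r$.

Take disjoint vertex sets of $G$, each inducing a connected subgraph of radius at most $r$. Contract each of them and delete all other vertices. The subgraphs of graphs obtained in this way are the \emph{depth-$r$ minors} of $G$, and $\nabla_r(G)$ is the largest ratio $|E(H)|/|V(H)|$ among the nonempty ones. It is nondecreasing in $r$.

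A \emph{weight function} is a function $\mu\colon V(G)\to\mathbb{R}_{\ge0}$ that is not identically zero. We write $\mu(F)=\sum_{v\in F}\mu(v)$ and $\supp\mu=\{v:\mu(v)>0\}$. For $K\ge1$, we say that $G$ is \emph{$(s,D,K)$-thin} if for every weight function $\mu$ there is a $D$-bounded set $F$ with
\[
\mu(F)>0\qquad\text{and}\qquad\mu(N^s[F])\le K\mu(F).
\]
This property is preserved when $D$ or $K$ is increased.

We use von Neumann's minimax theorem in the following form. Suppose that each of finitely many objects either passes or fails each of finitely many tests. Suppose also that for every probability distribution on the tests, some object passes a random test with probability at least $p$. Then there is a random object that passes each fixed test with probability at least $p$. Our proofs are existential, and we do not optimize constants.

\section{Proof of Lemma~\ref{lem:thin}}\label{sec:thin}

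The proof is an induction on $s$. The induction hypothesis will be used through the next lemma, which is the greedy step of the method.

\begin{lemma}\label{lem:family}
If $G$ is $(s,D,K)$-thin, then there is a random family $\Ff$ of $D$-bounded sets, pairwise at distance more than $s$, such that each vertex belongs to $\bigcup\Ff$ with probability exactly~$1/K$.
\end{lemma}
\begin{proof}
Let $\mu$ be a weight function, and take a set $F$ as in the definition of thinness. We may assume that $F\subseteq\supp\mu$. Put $F$ into the family, set the weights on $N^s[F]$ to zero, and repeat until all weights are zero. The chosen sets are pairwise at distance more than $s$. Each step collects at least a $1/K$ fraction of the weight it erases, so the family covers weight at least $\mu(V(G))/K$.

By the minimax theorem, there is a random such family that covers each vertex $v$ with some probability $p_v\ge1/K$. Now keep each vertex $v$ independently with probability $1/(Kp_v)$, and remove the other vertices from the sets of the family.
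\end{proof}

Next we construct the hubs. This is the only place where shallow minors are used.

\begin{lemma}\label{lem:hubs}
Let $\rho$ and $h$ be positive integers with $h\ge2\nabla_{4\rho}(G)$, and let $\mu$ be a probability distribution on $V(G)$. Then we can assign to each $x\in\supp\mu$ a walk $T(x)$ of length at most $4\rho$ that contains $x$, and a family $\Ll(x)$ of paths of length at most $4\rho$, so that
\begin{enumerate}
\item $\sum_x\mu(x)\,|\Ll(x)|\le5h^2$; and
\item for all $x,y\in\supp\mu$ with $\dist(x,y)\le\rho$, the walk $T(x)$ meets a path of $\Ll(y)$ or the walk $T(y)$ meets a path of $\Ll(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We build a growing family of disjoint vertex sets, called \emph{hubs}. Each hub is the union of at most $h$ paths of length at most $4\rho$ with a common first vertex. These paths are its \emph{legs}. A vertex $y$ outside all hubs \emph{sees} a hub if some path of length at most $4\rho$ leads from $y$ to that hub and has only its last vertex in a hub.

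If a vertex sees $h$ different hubs, we may take $h$ paths witnessing this and remove their last vertices. What remains are the legs of a new hub, which is adjacent to $h$ older hubs. To \emph{close} the family means to repeat this operation until every vertex outside the hubs sees fewer than $h$ hubs.

We proceed in rounds. Let $U_i$ be the union of the hubs at the end of round $i$, with $U_0=\emptyset$, and put
\[
R_i=\supp\mu\setminus N^{3\rho}[U_{i-1}].
\]
If $R_i=\emptyset$, we stop. Otherwise, in round $i$ we choose a vertex $v_i$ of $G$ that maximizes
\[
\theta_i=\mu(R_i\cap N^{3\rho}[v_i]).
\]
As $\theta_i>0$, we have $v_i\notin U_{i-1}$. We add $\{v_i\}$ as a hub with one leg, and close the family.

Let $n$ be the number of rounds. The sets $R_i$ decrease, and the sets $R_i\cap N^{3\rho}[v_i]$ are pairwise disjoint. Hence
\begin{equation}\label{eq:theta}
\theta_1\ge\theta_2\ge\dots\ge\theta_n\qquad\text{and}\qquad\theta_1+\dots+\theta_n\le1.
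\end{equation}

\begin{claim}\label{clm:legs}
If $\ell_i$ is the number of legs created in round $i$, then $\sum_{i=1}^n\ell_i\theta_i\le2h$.
\end{claim}
\begin{proof}
Suppose that closing creates $j$ hubs in total during the first $i$ rounds. Contracting the hubs present after round $i$ gives a depth-$4\rho$ minor with $i+j$ vertices and at least $hj$ edges. Thus $hj\le\frac h2(i+j)$, that is, $j\le i$. It follows that $\ell_1+\dots+\ell_i\le i+hj\le2hi$. Put $\theta_{n+1}=0$. Summation by parts and~\eqref{eq:theta} give
\[
\sum_{i=1}^n\ell_i\theta_i=\sum_{i=1}^n(\ell_1+\dots+\ell_i)(\theta_i-\theta_{i+1})\le2h\sum_{i=1}^ni(\theta_i-\theta_{i+1})=2h\sum_{i=1}^n\theta_i\le2h,
\]
as claimed.
\cqed\end{proof}

For $x\in\supp\mu$, let $a(x)\in\{1,\dots,n\}$ be the least $i$ with $\dist(x,U_i)\le3\rho$. Let $b(x)$ be the least $i$ with $\dist(x,U_i)\le\rho$, or $n+1$ if there is none. The walk $T(x)$ consists of a shortest path from $x$ to $U_{a(x)}$ and, if $b(x)\le n$, a shortest path from $x$ to $U_{b(x)}$, joined at $x$. The family $\Ll(x)$ consists of
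\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} all legs of the hubs that $x$ sees at the end of round $b(x)-1$; and
\item\label{L2} all legs created in round $a(x)$ that are at distance at most $2\rho$ from $x$.
\end{enumerate}

There are at most $h^2$ legs of type~\ref{L1}, since the family is closed at the end of each round. For type~\ref{L2} we count from the other side. Let $P$ be a leg created in round $i$. Every $x$ that lists $P$ under~\ref{L2} belongs to $R_i\cap N^{2\rho}[V(P)]$. As $P$ has length at most $4\rho$, the set $N^{2\rho}[V(P)]$ is covered by two balls of radius $3\rho$. By the choice of $v_i$, these vertices $x$ have total weight at most $2\theta_i$. Claim~\ref{clm:legs} now yields $\sum_x\mu(x)|\Ll(x)|\le h^2+4h\le5h^2$, which is (i).

For (ii), let $x,y\in\supp\mu$ be at distance at most $\rho$. The definitions imply $a(x)\le b(y)$.

Suppose first that $a(x)<b(y)$, and let $i=b(y)-1$. Go from $y$ to $x$ along a shortest path, and continue along $T(x)$ to $U_{a(x)}\subseteq U_i$. This walk has length at most $4\rho$. Its part from $y$ to $x$ lies in $N^\rho[y]$, and so avoids $U_i$. Hence its first vertex $z$ in $U_i$ lies on $T(x)$, and at the end of round $i$ the vertex $y$ sees the hub containing $z$. By~\ref{L1}, $z$ lies on a path of $\Ll(y)$.

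Suppose now that $a(x)=b(y)=i$. Then $i\le n$, and $T(y)$ contains a vertex $z\in U_i$ with $\dist(y,z)\le\rho$. By the minimality of $b(y)$, the vertex $z$ lies on a leg created in round $i$. Since $\dist(x,z)\le2\rho$, this leg belongs to $\Ll(x)$ by~\ref{L2}.
\end{proof}

We now turn the hubs into labels. Each vertex receives one label and a list of labels, and the list of a vertex should be likely to contain the label of any given vertex nearby. It is essential that $h$ and $K$ affect only the length of the lists, and not the distances.

\begin{lemma}\label{lem:lists}
Let $\sigma,k,m,h,K$ be positive integers, let $q\ge0$ be an integer, and put
\[
\rho=2k\sigma\qquad\text{and}\qquad M=20kmh^2K.
\]
Suppose that $G$ is $(3q,\rho,K)$-thin, and that
\[
h\ge2\nabla_{4\rho}(G),\qquad m(q+1)\ge4\rho+1,\qquad(4/3)^k\ge4m.
\]
Then there is a random pair of maps $L\colon V(G)\to V(G)$ and $\Lambda\colon V(G)\to2^{V(G)}$ such that
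\begin{enumerate}
\item in every outcome, $\dist(x,L(x))\le22k\sigma$ and $|\Lambda(x)|\le M$ for all $x$; and
\item $\PP(L(x)\notin\Lambda(w))\le1/4$ for all $x,w$ with $\dist(x,w)\le\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with a weak statement about pairs at distance up to $\rho$.

\begin{claim}\label{clm:weak}
Let $(X,Y)$ be a random pair of vertices at distance at most $\rho$ that has the same distribution as $(Y,X)$. Let $\mu$ be the distribution of $X$. Then there are sets $A,B\subseteq\supp\mu$ such that $A$ is nonempty and $9\rho$-bounded, and
\[
\PP(X\in A,\ Y\in B)\ge\frac{1}{4m}\,\mu(A)+\frac kM\,\mu(B).
\]
\end{claim}
\begin{proof}
Apply Lemma~\ref{lem:hubs} to $\mu$. Every walk of length at most $4\rho$ can be divided into at most $m$ \emph{segments}, each consisting of at most $q+1$ consecutive vertices. For each $x\in\supp\mu$, form a set $S(x)$ by choosing one vertex from each segment of $T(x)$.

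Let $\Ff$ be the random family given by Lemma~\ref{lem:family} for the parameters $(3q,\rho,K)$, chosen independently of $(X,Y)$. For $F\in\Ff$ put
\begin{align*}
A_F&=\{x\in\supp\mu:S(x)\cap F\neq\emptyset\},\\
B_F&=\{y\in\supp\mu:\text{some path of $\Ll(y)$ meets }N^q[F]\}.
\end{align*}
Since $A_F\subseteq N^{4\rho}[F]$, the set $A_F$ is $9\rho$-bounded.

Each vertex of $S(x)$ is covered by $\Ff$ with probability exactly $1/K$, so
\begin{equation}\label{eq:A}
\EE_\Ff\sum_{F\in\Ff}\mu(A_F)\le\frac mK.
\end{equation}
The members of $\Ff$ are pairwise at distance more than $3q$, so a segment meets at most one of the sets $N^q[F]$. Thus $y$ belongs to at most $m|\Ll(y)|$ of the sets $B_F$, and in every outcome
\begin{equation}\label{eq:B}
\sum_{F\in\Ff}\mu(B_F)\le5mh^2.
\end{equation}
By symmetry and Lemma~\ref{lem:hubs}(ii), with probability at least $1/2$ the walk $T(X)$ meets a path of $\Ll(Y)$. In that case some $z\in S(X)$ is at distance at most $q$ from this path. With probability $1/K$ the vertex $z$ belongs to some $F\in\Ff$, and then $X\in A_F$ and $Y\in B_F$. Therefore
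\begin{equation}\label{eq:AB}
\EE_\Ff\sum_{F\in\Ff}\PP(X\in A_F,\ Y\in B_F)\ge\frac1{2K}=\frac1{4m}\cdot\frac mK+\frac kM\cdot5mh^2.
\end{equation}
From \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:AB} we get
\[
\EE_\Ff\sum_{F\in\Ff}\Bigl(\PP(X\in A_F,\ Y\in B_F)-\frac1{4m}\,\mu(A_F)-\frac kM\,\mu(B_F)\Bigr)\ge0.
\]
The terms with $A_F=\emptyset$ are nonpositive, and by~\eqref{eq:AB} a term with $A_F\ne\emptyset$ occurs with positive probability. So some term with $A_F\neq\emptyset$ is nonnegative.
\cqed\end{proof}

We apply Claim~\ref{clm:weak} to the ends of a random walk with $k$ steps, and then find one step in which little is lost.

\begin{claim}\label{clm:strong}
Let $(X,W)$ be any random pair of vertices at distance at most $\sigma$, and let $\mu$ be the distribution of $X$. Then there are a nonempty $11\rho$-bounded set $A'\subseteq\supp\mu$ and a set $B'$ such that
\[
\PP(X\in A',\ W\notin B')+\frac1M\,\PP(W\in B')\le\frac14\,\PP(X\in A').
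\]
\end{claim}
\begin{proof}
Let $\nu$ be the distribution of $W$. For functions $g$ on $\supp\mu$ and $f$ on $\supp\nu$, put
\[
(Qg)(w)=\EE[\,g(X)\mid W=w\,]\qquad\text{and}\qquad(Q^*f)(x)=\EE[\,f(W)\mid X=x\,].
\]
Both operators are monotone, fix the constants, and preserve expectations. Their composition $P=Q^*Q$ is the transition operator of a Markov chain on $\supp\mu$, with
\[
\mu(x)P(x,x')=\sum_{w\in\supp\nu}\frac{\PP(X=x,W=w)\,\PP(X=x',W=w)}{\nu(w)}.
\]
So the chain is reversible with respect to $\mu$, and each step moves by distance at most $2\sigma$. Start it from $\mu$ and run it for $k$ steps. The first and last states form a pair as in Claim~\ref{clm:weak}. We obtain a nonempty $9\rho$-bounded set $A$ and a set $B$ with
\begin{equation}\label{eq:return}
\sum_{y\in B}\mu(y)\,(P^k\one_A)(y)\ge\frac1{4m}\,\mu(A)+\frac kM\,\mu(B).
\end{equation}

Define functions $g_0,\dots,g_k\colon\supp\mu\to[0,1]$ by
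\[
g_0=\one_A\qquad\text{and}\qquad g_{j+1}=Q^*\bigl(\max\{Qg_j-1/M,\ 0\}\bigr),
\]
and let $e_j=\EE\,g_j(X)$. Then $\mu(A)=e_0\ge e_1\ge\dots\ge e_k$, and each $g_j$ vanishes outside $N^\rho[A]$. Since $g_{j+1}\ge Pg_j-1/M$, we have $g_k\ge P^k\one_A-k/M$. Summing over $B$ with weights $\mu$ and using~\eqref{eq:return}, we find
\[
e_k\ge\frac{e_0}{4m}\ge(3/4)^ke_0>0.
\]
Hence $e_{j+1}\ge\frac34e_j$ for some $j<k$. Put $g=g_j$ and $B'=\{w\in\supp\nu:(Qg)(w)>1/M\}$. Then
\[
\frac14\,\EE\,g(X)\ge e_j-e_{j+1}=\EE\min\{(Qg)(W),\,1/M\}=\EE\bigl[g(X)\one_{W\notin B'}\bigr]+\frac1M\,\nu(B').
\]
In terms of the level sets $A_\tau=\{x:g(x)>\tau\}$, this reads
\[
\int_0^1\Bigl(\PP(X\in A_\tau,\ W\notin B')+\frac1M\,\nu(B')-\frac14\,\mu(A_\tau)\Bigr)\,d\tau\le0.
\]
The integrand is nonnegative when $A_\tau=\emptyset$, and $A_\tau\neq\emptyset$ for all small $\tau$. So it is nonpositive for some $\tau$ with $A_\tau\ne\emptyset$. We take $A'=A_\tau$, which is $11\rho$-bounded because it lies in $N^\rho[A]$.
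\cqed\end{proof}

Now fix a random pair $(X,W)$ of vertices at distance at most $\sigma$. By the minimax theorem, it suffices to find one pair $(L,\Lambda)$ that satisfies (i) and $\PP(L(X)\notin\Lambda(W))\le1/4$.

We choose sets $A_1,B_1,A_2,B_2,\dots$ greedily. Let $E_i$ be the event that $X\notin A_1\cup\dots\cup A_{i-1}$. As long as $\PP(E_i)>0$, apply Claim~\ref{clm:strong} to $(X,W)$ conditioned on $E_i$. This gives a nonempty $11\rho$-bounded set $A_i$, disjoint from $A_1,\dots,A_{i-1}$, and a set $B_i$ with
\begin{equation}\label{eq:greedy}
\PP(X\in A_i,\ W\notin B_i)+\frac1M\,\PP(E_i\text{ and }W\in B_i)\le\frac14\,\PP(X\in A_i).
\end{equation}
At the end, the sets $A_i$ partition the support of $X$. Pick $z_i\in A_i$, let $L(x)=z_i$ for $x\in A_i$, and let $L(x)=x$ for all other $x$. Let $\Lambda(w)$ consist of the vertices $z_i$ for the first $M$ indices $i$ with $w\in B_i$, or for all such indices if there are fewer. Then (i) holds, as $11\rho=22k\sigma$.

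Let $x\in A_i$. If $L(x)\notin\Lambda(w)$, then $w\notin B_i$, or $w\in B_j$ for more than $M$ indices $j\le i$. Thus
\[
\one_{L(x)\notin\Lambda(w)}\le\one_{w\notin B_i}+\frac1M\,\bigl|\{j\le i:w\in B_j\}\bigr|.
\]
For $(x,w)=(X,W)$, the expectation of the right side is the sum over all $i$ of the left sides of~\eqref{eq:greedy}. This sum is at most $1/4$.
\end{proof}

Lemma~\ref{lem:lists} handles one pair of vertices at a time, while Lemma~\ref{lem:thin} concerns whole balls. We bridge the gap by using Lemma~\ref{lem:lists} at two scales.

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
Put
\[
k=100,\qquad C=4000k^2,\qquad m=15C.
\]
Then $(4/3)^k>10^{12}>4m$. Fix a graph $G$ and a positive integer $h$, and put
\[
K=60kmh^2\qquad\text{and}\qquad M=20kmh^2K=K^2/3.
\]
We prove by induction on $s$ that if $h\ge2\nabla_{Cs}(G)$, then $G$ is $(s,Cs,K)$-thin. Taking $h=\lfloor2\nabla_{Cs}(G)\rfloor+1$ then gives the lemma with $c_0=240km$.

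For $s=0$, a single vertex of positive weight will do. Let $s\ge1$, and put
\[
\sigma_1=4s\qquad\text{and}\qquad\sigma_2=22k\sigma_1=88ks.
\]
We check that Lemma~\ref{lem:lists} applies to each $\sigma\in\{\sigma_1,\sigma_2\}$. We have $\rho=2k\sigma\le176k^2s$. Hence $4\rho\le Cs$, and so $h\ge2\nabla_{4\rho}(G)$. Let $q=\lfloor\rho/(3C)\rfloor$. Then $3q\le\rho/C<s$, so by induction $G$ is $(3q,3qC,K)$-thin, and therefore $(3q,\rho,K)$-thin. Finally, $m(q+1)>5\rho\ge4\rho+1$.

Let $(L_1,\Lambda_1)$ and $(L_2,\Lambda_2)$ be independent random pairs given by Lemma~\ref{lem:lists} for $\sigma_1$ and $\sigma_2$. We write $\PP_1$ for probability over the first pair only. Given an outcome of $(L_2,\Lambda_2)$, call a vertex $x$ \emph{good} if
\[
\PP_1\bigl(L_2(x)\notin\Lambda_2(L_1(x))\bigr)\le1/2.
\]
We always have $\dist(x,L_1(x))\le\sigma_2$, so the left side has expectation at most $1/4$. By Markov's inequality, each vertex is good with probability at least $1/2$.

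Let $\mu$ be a weight function. Fix an outcome of $(L_2,\Lambda_2)$ in which the good vertices have weight at least $\mu(V(G))/2$. For $z\in V(G)$, let $F_z$ be the set of good vertices $x$ with $L_2(x)=z$.

\begin{claim}\label{clm:overlap}
Every vertex $y$ belongs to $N^{4s}[F_z]$ for at most $4M^2$ vertices $z$.
\end{claim}
\begin{proof}
Let $\Gamma=\bigcup_{u\in\Lambda_1(y)}\Lambda_2(u)$. This is a random set of size at most $M^2$. Suppose that $\dist(x,y)\le4s=\sigma_1$ for some $x\in F_z$. Then
\[
\PP_1\bigl(L_1(x)\in\Lambda_1(y)\bigr)\ge3/4\qquad\text{and}\qquad\PP_1\bigl(z\in\Lambda_2(L_1(x))\bigr)\ge1/2.
\]
When both events occur, $z\in\Gamma$. Hence $\PP_1(z\in\Gamma)\ge1/4$. On the other hand, $\sum_z\PP_1(z\in\Gamma)\le M^2$.
\cqed\end{proof}

By Claim~\ref{clm:overlap},
\[
\sum_z\mu(N^{4s}[F_z])\le4M^2\mu(V(G))\le8M^2\sum_z\mu(F_z).
\]
As $8M^2\le K^4$, some $z$ satisfies $\mu(F_z)>0$ and $\mu(N^{4s}[F_z])\le K^4\mu(F_z)$. The weight cannot grow by a factor larger than $K$ in each of four consecutive steps of length $s$. So for some $j\in\{0,1,2,3\}$, the set $F=N^{js}[F_z]$ satisfies $\mu(N^s[F])\le K\mu(F)$. Every vertex of $F$ is at distance at most $22k\sigma_2+3s=1936k^2s+3s\le Cs/2$ from $z$. Thus $F$ is $Cs$-bounded, and the induction is complete.
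\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We repeatedly sample the family from Lemma~\ref{lem:family} and enlarge its members by a random radius.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a=\lfloor D/(2c_0+2)\rfloor$. If $a=0$, then the partition into singletons works, provided that $c\ge2c_0+2$. So assume that $a\ge1$, and hence $a\ge D/(4c_0+4)$. Put $K=c_0(1+\nabla_D(G))^2$. By Lemma~\ref{lem:thin}, $G$ is $(2a,2c_0a,K)$-thin. Let $\Ff$ be the corresponding random family from Lemma~\ref{lem:family}.

Put $\lambda=\ln(K+1)/a$, and define
\[
\varphi(j)=\frac{(K+1)e^{-\lambda j}-1}{K}\qquad\text{for }0\le j\le a.
\]
Then $\varphi$ decreases from $\varphi(0)=1$ to $\varphi(a)=0$. Extend it by $\varphi(j)=1$ for $j<0$ and by $\varphi(j)=0$ for $a<j\le\infty$. When $j$ increases by one, $\varphi(j)+1/K$ is multiplied by at least $e^{-\lambda}$. Consequently,
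\begin{equation}\label{eq:phi}
\varphi(j)-\varphi(j+2r)\le2\lambda r\bigl(\varphi(j)+1/K\bigr)\qquad\text{for all }j.
\end{equation}
Let $R\in\{0,\dots,a-1\}$ be independent of $\Ff$, with $\PP(R\ge j)=\varphi(j)$.

In each round we draw a fresh copy of $(\Ff,R)$. The sets $N^R[F]$ for $F\in\Ff$ are pairwise disjoint, and they are $D$-bounded because $2c_0a+2a\le D$. The vertices of $N^R[F]$ that were not used in earlier rounds, if there are any, form a new part. With probability $1$, all vertices are eventually used.

Fix $v$ and $r$. In a given round, let $d=\dist(v,\bigcup\Ff)$. Call the round \emph{relevant} if $R\ge d-r$, and \emph{successful} if $R\ge d+r$. A round that is not relevant uses no vertex of $N^r[v]$. So if the first relevant round is successful, then $N^r[v]$ lies in one part.

A round is relevant with probability $p=\EE\,\varphi(d-r)\ge\PP(d=0)=1/K$. By~\eqref{eq:phi}, it is relevant but not successful with probability at most $2\lambda r(p+1/K)\le4\lambda rp$. The rounds are independent and identically distributed, so $N^r[v]$ is split with probability at most
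\[
4\lambda r\le16(c_0+1)\cdot\frac rD\cdot\ln(K+1).
\]
Since $\ln(K+1)=\Oh(\log(2+\nabla_D(G)))$, the theorem follows.
\end{proof}

\section{From partitions to property A}\label{sec:A}

The deductions in this section are standard, and we include them for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose $D$ with $c\frac rD\log(2+\nabla_D(\Cc))\le\eps/2$. For polynomial expansion, a sufficiently large multiple of $\lceil\frac r\eps\log\frac r\eps\rceil$ has this property. Take the random partition from Theorem~\ref{thm:main}.

For (i), let $Z$ be the set of vertices $v$ such that $N^r[v]$ is not split. Two vertices of $Z$ that are adjacent in $G^r$ lie in the same part. Hence every component of $G^r[Z]$ is contained in a part.

For (ii), fix an ordering of $V(G)$, and let $\xi_v$ be the distribution of the least vertex in the part containing $v$. Then $\|\xi_u-\xi_v\|_1$ is at most twice the probability that $u$ and $v$ lie in different parts. If $\dist(u,v)\le r$, this gives $\|\xi_u-\xi_v\|_1\le\eps$.
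\end{proof}

Property A was introduced as a criterion for coarse embeddability into Hilbert space. For polynomial expansion, the embedding technique of Rao~\cite{Rao99} turns Theorem~\ref{thm:main} into an embedding that almost preserves distances, regardless of the size of the graph.

\begin{corollary}
For every class $\Cc$ of polynomial expansion there is $\delta>0$ such that every connected $G\in\Cc$ has a $1$-Lipschitz map $f$ into a Hilbert space with
\[
\|f(u)-f(v)\|\ge\delta\cdot\frac{d}{\log^2d}\qquad\text{whenever }d=\dist(u,v)\ge2.
\]
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, there is $\beta\ge1$, depending only on $\Cc$, such that for each $j\ge0$ some random $2^j$-bounded partition splits every ball of radius $r$ with probability at most $\beta(j+1)r/2^j$. Give its parts independent uniformly random signs. For a vertex $v$ in a part $F$, let $f_j(v)$ be the sign of $F$ times $\min\{2^j,\dist(v,V(G)\setminus F)\}$. Then $f_j$ is a $2$-Lipschitz map into the space $L^2$ of random variables.

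With probability at least $1/2$ we have $|f_j(u)|\ge2^j/(2\beta(j+1))$. If $\dist(u,v)>2^j$, then $u$ and $v$ always lie in different parts, so $f_j(u)$ and $f_j(v)$ are orthogonal. In that case $\|f_j(u)-f_j(v)\|\ge2^j/(3\beta(j+1))$.

Let $f$ be the direct sum of the maps $f_j/(3(j+1))$ over all $j$ with $2^j<|V(G)|$. It is $1$-Lipschitz, since $\frac49\sum_j(j+1)^{-2}<1$. The summand with $2^j<d\le2^{j+1}$ gives the lower bound.
\end{proof}

\section{Negative examples}\label{sec:lower}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
There is a constant $0<\alpha\le1$ such that for infinitely many $n$ there is an $n$-vertex cubic graph $H_n$ in which at least $\alpha|S|$ edges leave every set $S$ of at most $n/2$ vertices; see~\cite{HLW06}. Let $G_{n,\ell}$ be obtained from $H_n$ by replacing each edge with a path of length~$\ell$. We call the vertices of $H_n$ \emph{principal}. A $D$-bounded set in $G_{n,\ell}$ contains at most $3\cdot2^{D/\ell}$ principal vertices. Moreover, at most $b+2$ edges leave a connected set with $b$ principal vertices. Hence
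\begin{equation}\label{eq:nabla}
\nabla_r(G_{n,\ell})\le1+\tfrac12\min\{n,\ 3\cdot4^{r/\ell}\}.
\end{equation}

For (i), fix an integer $\ell\ge2/\gamma$, and let $\Cc$ consist of the graphs $G_{n,\ell}$. By~\eqref{eq:nabla}, $\nabla_r(\Cc)\le3\cdot2^{\gamma r}$ for all $r$. Take $r=\ell$ and $\eps=\alpha/5$. Given $D$, choose $n$ so large that every $2D$-bounded set contains at most $n/2$ principal vertices.

If Theorem~\ref{thm:A}(i) held, then some outcome of $Z$ would contain at least $(1-\eps)n$ principal vertices. Each component of the subgraph of $H_n$ induced by them has at most $n/2$ vertices, and all edges of $H_n$ leaving it end outside $Z$. So $\alpha(1-\eps)n\le3\eps n$, which is false.

If Theorem~\ref{thm:A}(ii) held, then for each $z$ the function $v\mapsto\xi_v(z)$ would be nonzero on at most $n/2$ principal vertices. Applying the expansion of $H_n$ to its level sets gives
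\[
\sum_{uv\in E(H_n)}|\xi_u(z)-\xi_v(z)|\ge\alpha\sum_{v\in V(H_n)}\xi_v(z).
\]
Summing over $z$ yields $\frac32\eps n\ge\alpha n$, which is also false.

For (ii), let $\Cc$ consist of the graphs $G_{n,n}$. By~\eqref{eq:nabla}, $\nabla_r(G_{n,n})$ is at most $7$ for $r\le n$, and at most $1+r/2$ for $r\ge n$. Let $n\ge16$ and $D=n\lfloor\log n-3\rfloor$. Every $D$-bounded set contains at most $n/2$ principal vertices. So a $D$-bounded partition separates the ends of at least $\alpha n/2$ edges of $H_n$, and therefore splits at least $\alpha n/2$ of the $3n^2/2$ edges of $G_{n,n}$. Thus every random $D$-bounded partition splits some edge with probability at least $\alpha/(3n)=\Omega(\log D/D)$.
\end{proof}

\end{document}
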